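\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}

\title{Non-rational smooth projective schemes over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
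We construct smooth projective schemes over $\Z$ whose generic fibers are unirational but not stably rational over $\Q$. We determine the fields over which they become rational; these include $\F_p$ and $\Q_p$ for every prime $p$. The real locus can be connected, and it can have arbitrarily many components. Good reduction is shown by a criterion in terms of logarithmic differential forms.

By the same construction, we obtain geometrically rational counterexamples to the Hasse principle with everywhere good reduction over infinitely many real quadratic fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:1}

Let $X$ be a smooth projective scheme over $\Z$. The problem of deciding which varieties over $\Q$ occur as the generic fiber of such a scheme is discussed by Mazur \cite{Ma86}. The known results are mostly restrictions. Abrashkin \cite{Ab90} and Fontaine \cite{Fo93} proved that $h^{i,j}(X_\Q)=0$ for $i\ne j$ and $i+j\le3$. Schr\"oer \cite{Sc23} excluded Enriques surfaces. Recently, Bernasconi, Martin and Patakfalvi \cite{BMP26} classified the surfaces of negative Kodaira dimension that occur.

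The standard examples, such as split flag schemes, toric schemes and their blowups along smooth centers, are rational over $\Q$. Buzzard \cite{Bu09} observed, in reply to a question of Poonen, that the quadric defined by the lattice $E_8$ is smooth over $\Z$ and has no section. It fails to be rational because it has no real point. This leaves the L\"uroth problem for varieties with everywhere good reduction: if $X_\Q$ is unirational over $\Q$, is it rational over $\Q$? We prove that the answer is negative, even for stable rationality. We know of no earlier counterexample.

\begin{thm}[Theorem~\ref{main}]\label{0.1}
Let $n\ge3$ and $r\ge0$ be integers. There exists a smooth projective scheme $X$ over $\Z$ with geometrically connected fibers and with the following properties:
\begin{enumerate}
\item The variety $X_\Q$ is unirational over $\Q$.
\item If $-1$ is a sum of $2^{n-1}$ squares in a field $k$, then $X_k$ is rational over $k$. For every other field $k$, the variety $X_k$ is not stably rational over $k$.
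\item The manifold $X(\R)$ has exactly $2^r$ connected components.
\end{enumerate}
\end{thm}

Thus $X$ is rational over every $\F_p$, every $\Q_p$ and every totally imaginary number field, and it is not stably rational over $\Q$ or $\R$. For $n=3$ and $r=1$, the scheme $X$ has relative dimension $30$ and is birational to the subscheme of $(\A^8)^4$ defined by
\[
q(x_3)=(1-q(x_1))(1-q(x_2)),\qquad q(x_4)=(1-q(x_2))(1-q(x_1)-q(x_2)),
\]
where $q$ is the quadratic form of $E_8$.

The proof has two parts. The first is the construction of a model that is smooth at all primes. Let $U$ be the complement of a divisor with relative simple normal crossings in a smooth projective scheme. We consider equations $q_j(x_j)=f_j$, where the $q_j$ are non-degenerate quadratic forms and the $f_j$ are units on $U$. The quadrics degenerate along common divisors, so the fiber product of their projective closures is singular in general. We show that $d\log q_j$ vanishes nowhere on a suitable compactification, also in characteristic $2$. This property is preserved by blowing up strata of the boundary, and it gives a smooth projective model. The criterion is close to the theory of sch\"on compactifications of Tevelev \cite{Te07}.

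The second part uses unramified cohomology, following Colliot-Th\'el\`ene and Ojanguren \cite{CO89}. We take five units $f_1,\dots,f_4,g$ on the complement of six lines in $\bfP^2$. They are independent modulo squares, but a discrete valuation that is even on all the $f_j$ is also even on $g$. This makes the symbol $(-1,\dots,-1,g)$ unramified. For $r\ge1$, non-rationality over $\R$ also follows from the classical obstruction given by a disconnected real locus. Geometrically rational real varieties that have connected real locus and are not rational were known without any condition on the reduction; see for example \cite{BW20}.

If we replace $E_8$ by the norm form of an unramified quadratic extension, the symbol becomes a Brauer class. It then gives an obstruction of the same kind as in the example of Iskovskikh \cite{Is71}.

\begin{thm}[Theorem~\ref{hasse}]\label{0.2}
Let $K$ be a number field having a quadratic extension that is unramified at every finite place and ramified at some real place. There exists a smooth projective scheme over $\calO_K$ with geometrically rational fibers that has a point over every completion of $K$ and no point over $K$.
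\end{thm}

Two stronger questions remain open. Our examples are rational over $\C$, so we do not settle the L\"uroth problem for the complex fiber of a smooth projective scheme over $\Z$. Nor do we settle the Hasse principle over $\Z$, since $\Q$ does not satisfy the assumption of Theorem~\ref{0.2}.

The paper is organized as follows. In Section~\ref{sec:2}, we prove the existence of smooth projective models. In Section~\ref{sec:3}, we define the schemes and state the facts on quadratic forms that we use. In Section~\ref{sec:4}, we produce a non-constant unramified class. In Section~\ref{sec:5}, we prove Theorem~\ref{0.1}. In Section~\ref{sec:6}, we prove Theorem~\ref{0.2} and give an example.

\section{Smooth projective models}\label{sec:2}

In this section, we compactify fiber products of affine quadrics. Let $R$ be the ring of integers of a number field.

\subsection{A smoothness criterion}

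By a \emph{pair} $(Z,D)$, we mean a smooth projective scheme $Z$ over $R$ and a divisor $D=\bigcup_iD_i$ with simple normal crossings relative to $R$. This means that, near each point, there are \'etale coordinates $t_1,\dots,t_d$ over $R$ such that the $D_i$ containing the point are defined by $t_1,\dots,t_a$. We do not require the $D_i$ to be connected. The open subscheme $Z-D$ is dense in every fiber. The sheaf $\Omega^1_{Z/R}(\log D)$ has the local basis $d\log t_1,\dots,d\log t_a,dt_{a+1},\dots,dt_d$. A unit $h$ on $Z-D$ is locally the product of a unit on $Z$ and a monomial in $t_1,\dots,t_a$, so $d\log h$ is a global section of this sheaf.

Let $\pi\colon Z'\to Z$ be the blowup along $D_i\cap D_j$ for some $i\ne j$. Let $D'$ consist of the strict transforms and the exceptional divisor. The charts $(t_i,t_j/t_i)$ and $(t_i/t_j,t_j)$ show that $(Z',D')$ is a pair and that we have
\begin{equation}\label{2.1}
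\pi^*\Omega^1_{Z/R}(\log D)=\Omega^1_{Z'/R}(\log D').
\end{equation}
We call $\pi$ a \emph{boundary blowup}. It induces an isomorphism $Z'-D'\to Z-D$.

\begin{lemma}[\textit{cf.} \cite{Go05}]\label{2.2}
Let $(Z,D)$ be a pair, and let $h$ be a unit on $Z-D$. After finitely many boundary blowups, $h$ extends to a morphism to $\bfP^1_R$.
\end{lemma}

\begin{proof}
Splitting the $D_i$ into connected components, we write $\operatorname{div}h=\sum a_iD_i$. We call $(D_i,D_j)$ \emph{bad} if $a_i>0>a_j$ and $D_i\cap D_j\ne\emptyset$, and in that case we put
\[
\sigma(D_i,D_j)=\bigl(\max(a_i,-a_j),\min(a_i,-a_j)\bigr).
\]
If no couple is bad, then $h$ or $h^{-1}$ is regular at each point, and the assertion holds.

Otherwise, we take a bad couple $(D_i,D_j)$ with $\sigma$ maximal in the lexicographic order and blow up $D_i\cap D_j$. Replacing $h$ by $h^{-1}$ if necessary, we assume $a_i\ge-a_j$. The order $a=a_i+a_j$ of $h$ along the exceptional divisor $E$ satisfies $0\le a<a_i$. A bad couple involving $E$ therefore consists of $E$ and the strict transform of some $D_l$ with $a_l<0$. Since $D_l$ meets $D_i$, the couple $(D_i,D_l)$ was bad, and we have
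\[
\sigma(E,D_l)<\sigma(D_i,D_l)\le\sigma(D_i,D_j).
\]
The other bad couples come from bad couples on $Z$, and the strict transforms of $D_i$ and $D_j$ are disjoint. Hence either the maximum of $\sigma$ decreases, or it is unchanged and is attained by fewer couples. The process therefore stops.
\end{proof}

\begin{prop}\label{2.3}
Let $(Z,D)$ be a pair, and let $h_1,\dots,h_m$ be units on $Z-D$. Assume that $d\log h_1,\dots,d\log h_m$ are linearly independent in the fiber of $\Omega^1_{Z/R}(\log D)$ at every point of $Z$. Let $V\subset Z-D$ be defined by $h_1=\dots=h_m=1$. Then there exists a pair $(X,D_X)$ with $X-D_X=V$ such that $V\to Z$ extends to $X$.
\end{prop}

\begin{proof}
By \eqref{2.1}, the assumption is preserved by boundary blowups. Applying Lemma~\ref{2.2} to the $h_j$ in turn, we may assume that they define a morphism $Z\to(\bfP^1_R)^m$. Let $X$ be the inverse image of the section $(1,\dots,1)$. It is projective over $R$, and we have $X\cap(Z-D)=V$.

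Let $x\in X$, and let $t_1,\dots,t_a$ be local equations of the $D_i$ containing $x$. The $h_j$ are units at $x$. The map
\[
\Omega^1_{Z/R}\otimes k(x)\longrightarrow\Omega^1_{Z/R}(\log D)\otimes k(x)
\]
sends the independent elements $dt_1,\dots,dt_a$ to zero, and it sends $dh_1,\dots,dh_m$ to independent elements. Hence $dt_1,\dots,dt_a,dh_1,\dots,dh_m$ are independent at $x$, so $t_1,\dots,t_a,h_1-1,\dots,h_m-1$ are part of a system of \'etale coordinates. Thus $(X,X\cap D)$ is a pair.
\end{proof}

\subsection{Quadratic forms}

Let $M$ be a projective $R$-module of finite rank $N\ge2$, and let $q\colon M\to R$ be a quadratic form. We say that $q$ is \emph{non-degenerate} if $b(x,y)=q(x+y)-q(x)-q(y)$ is a perfect pairing. We write $\A(M)$ for the vector bundle attached to $M$ and $\bfP(M)$ for the scheme of lines in $M$.

\begin{lemma}\label{2.4}
Assume that $q$ is non-degenerate. There exists a pair $(Z_q,D_q)$ such that $Z_q-D_q$ is the open subscheme $\{q\ne0\}$ of $\A(M)$ and the section $d\log q$ of $\Omega^1_{Z_q/R}(\log D_q)$ vanishes nowhere.
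\end{lemma}

\begin{proof}
Let $Z_q\to\bfP(M)$ be the $\bfP^1$-bundle obtained by adding a section at infinity to the tautological line bundle. Let $D_q$ consist of the zero section, the section at infinity and the inverse image of the quadric $q=0$. Its complement is $\{q\ne0\}$.

The remaining assertions are local on $\Spec R$, so we take a basis $e_1,\dots,e_N$ of $M$. By symmetry, it is enough to consider the chart $\bfP^1\times\A^{N-1}$ with coordinates $(t,y)$ given by $x=t\xi$ and $\xi=e_1+y_2e_2+\dots+y_Ne_N$. We put $q_1(y)=q(\xi)$.

We claim that $dq_1\ne0$ at every point of $\A^{N-1}$ where $2q_1$ vanishes. Otherwise, we would have $b(\xi,e_i)=0$ for $i\ge2$ and $b(\xi,\xi)=2q_1=0$ at that point. Since $\xi,e_2,\dots,e_N$ is a basis, this contradicts the non-degeneracy.

By the claim, the divisor $q_1=0$ is smooth over $R$, so $(Z_q,D_q)$ is a pair. We have
\[
d\log q=2\,d\log t+d\log q_1,
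\]
and the two terms lie in the direct summands coming from $\bfP^1$ and $\A^{N-1}$, respectively. The first summand is generated by $d\log t$. Hence $d\log q$ is non-zero at every point of characteristic different from $2$. At a point of characteristic $2$, the second term is non-zero. Indeed, it is a member of a local basis if $q_1=0$, and the claim applies if $q_1\ne0$.
\end{proof}

\begin{thm}\label{2.5}
Let $(B,D_B)$ be a pair, and let $f_1,\dots,f_m$ be units on $U=B-D_B$. Let $(M_j,q_j)$, $1\le j\le m$, be non-degenerate quadratic forms over $R$. Let
\[
V\subset U\times\A(M_1)\times\dots\times\A(M_m)
\]
be defined by $q_j(x_j)=f_j$ for $1\le j\le m$. Then there exists a pair $(X,D_X)$ with $X-D_X=V$ such that $V\to U$ extends to a morphism $X\to B$.
\end{thm}

\begin{proof}
We take $Z=B\times\prod_jZ_{q_j}$ with the product boundary and put $h_j=q_j/f_j$. The logarithmic cotangent bundle of $Z$ is the direct sum of those of the factors. The component of $d\log h_j$ in the summand of $Z_{q_i}$ is zero for $i\ne j$, and it vanishes nowhere for $i=j$ by Lemma~\ref{2.4}. Hence Proposition~\ref{2.3} applies.
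\end{proof}

\section{Construction}\label{sec:3}

In this section, we choose the base and the units in Theorem~\ref{2.5}.

\subsection{Definition of the schemes}

Let $u,w$ be affine coordinates on $\bfP^2_R$. We put
\[
U=\Spec R\left[u,w,\frac1{uw(1-u)(1-w)(1-u-w)}\right].
\]
The complement of $U$ in $\bfP^2_R$ consists of the six lines joining the four sections
\[
(1:0:0),\quad(0:1:0),\quad(1:0:1),\quad(0:1:1).
\]
Any three of these vectors have determinant $\pm1$, so the four points are in general position in every fiber. Let $B$ be the blowup of $\bfP^2_R$ along the four sections. The strict transforms of the six lines and the four exceptional curves make $B$ a pair with open part $U$. We consider the units
\begin{gather*}
f_1=u,\qquad f_2=w,\qquad f_3=(1-u)(1-w),\qquad f_4=(1-w)(1-u-w),\\
g=1-w.
\end{gather*}

\begin{definition}\label{3.1}
Let $q$ and $q'$ be non-degenerate quadratic forms over $R$. We define $V(q)$ to be the scheme over $U$ given by
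\[
q(x_j)=f_j\qquad(1\le j\le4),
\]
and we define $V(q,q')$ to be the scheme over $V(q)$ given by the further equation $q'(z)=g$. We fix smooth projective models $X(q)\supset V(q)$ and $X(q,q')\supset V(q,q')$ as in Theorem~\ref{2.5}.
\end{definition}

\begin{lemma}\label{3.2}
Let $k$ be a field over $R$. If $q_k$ is isotropic, then $X(q)_k$ is integral and rational over $k$. If $q'_k$ is also isotropic, the same holds for $X(q,q')_k$. In particular, all the fibers of these schemes are geometrically integral and geometrically rational.
\end{lemma}

\begin{proof}
In any characteristic, a non-degenerate isotropic form can be written as $y_1y_2+q_0(y_3,\dots,y_N)$. Let $f$ be a unit on an integral $k$-scheme $S$. The scheme over $S$ defined by $y_1y_2+q_0=f$ is integral, and solving for $y_2$ shows that it is birational to $S\times\A^{N-1}$. We apply this to the equations in turn, starting with $S=U_k$. Since $V(q)$ and $V(q,q')$ are dense in every fiber of their models, the assertion follows.
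\end{proof}

\subsection{Pfister forms}\label{s3.2}

Let $F$ be a field of characteristic $0$. We write $\rmH^i(F)=\rmH^i(F,\Z/2\Z)$ and denote the class of $a\in F^\times$ in $\rmH^1(F)$ by $(a)$. For $n\ge1$, let
\[
\varphi=\langle1,-a_1\rangle\otimes\dots\otimes\langle1,-a_n\rangle
\]
be an $n$-fold Pfister form, and let $e=(a_1)\cup\dots\cup(a_n)$ be its symbol. We use the following known facts. In the first three, Milnor $K$-theory modulo $2$ is identified with Galois cohomology by \cite{Vo03}.

\begin{enumerate}
\item[(P1)] The form $\varphi$ is isotropic if and only if $e=0$; see \cite[Chapter X]{La05}.
\item[(P2)] If $\varphi$ represents $f\in F^\times$, then $e\cup(f)=0$. This is (P1) for $\varphi\otimes\langle1,-f\rangle$.
\item[(P3)] Let $f\in F^\times$, and let $F'$ be the function field of the quadric $\varphi(x)=f$. The kernel of $\rmH^{n+1}(F)\to\rmH^{n+1}(F')$ is generated by $e\cup(f)$; see \cite[Theorem 2.1]{OVV07}.
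\item[(P4)] If $\varphi$ is anisotropic, it remains so over the function field of the quadric defined by a form of dimension greater than $2^n$. This follows from the subform theorem, since an isotropic Pfister form is hyperbolic; see \cite[Chapter X]{La05}.
\item[(P5)] The sum of $2^n$ squares is isotropic over $F$ if and only if $-1$ is a sum of $2^{n-1}$ squares in $F$. This is Pfister's theorem that a finite level is a power of $2$; see \cite[Chapter XI]{La05}.
\end{enumerate}

\section{Unramified cohomology}\label{sec:4}

In this section, we show that $X(q)_k$ is not stably rational when $q_k$ is an anisotropic Pfister form.

Let $k$ be a field of characteristic $0$, and let $F$ be a finitely generated extension of $k$. A discrete valuation $v\colon F^\times\twoheadrightarrow\Z$ trivial on $k$, with residue field $\kappa(v)$, defines a residue map $\partial_v\colon\rmH^{n+1}(F)\to\rmH^n(\kappa(v))$. It kills the image of $\rmH^{n+1}(k)$. For $e\in\rmH^n(k)$ and $f\in F^\times$, we have
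\begin{equation}\label{4.1}
\partial_v(e\cup(f))=v(f)\cdot e_{\kappa(v)}.
\end{equation}
The group $\rmH^{n+1}_{\nr}(F/k)$ is the intersection of the kernels of all the $\partial_v$. We call a class \emph{constant} if it comes from $\rmH^{n+1}(k)$. If $F$ is stably rational over $k$, every class in $\rmH^{n+1}_{\nr}(F/k)$ is constant by \cite[Proposition 1.2]{CO89}.

The following property is the reason for our choice of units.

\begin{lemma}\label{4.2}
Let $v$ be a discrete valuation on a field containing $k(u,w)$. If $v(f_1),\dots,v(f_4)$ are even, then $v(g)$ is even.
\end{lemma}

\begin{proof}
Suppose that $v(g)=v(1-w)$ is odd. Since $v(f_3)$ and $v(f_4)$ are even, $v(1-u)$ and $v(1-u-w)$ are odd. If $v(1-u)$ were negative, it would be equal to the even integer $v(u)$. Hence we have $v(1-u)>0$. For the same reason, we have $v(1-w)>0$. Then
\[
1-u-w=(1-u)+(1-w)-1
\]
has valuation $0$, which is a contradiction.
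\end{proof}

\begin{prop}\label{4.3}
Let $k$ be a field of characteristic $0$ over $R$. Assume that $q_k$ is an $n$-fold Pfister form with symbol $e$. Let $F$ be the function field of $V(q)_k$, and put $\beta=e\cup(g)\in\rmH^{n+1}(F)$.
\begin{enumerate}
\item For every finitely generated extension $F'$ of $F$, the image of $\beta$ lies in $\rmH^{n+1}_{\nr}(F'/k)$.
\item If $q_k$ is anisotropic, then $\beta$ is not constant.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $v$ be a discrete valuation of $F'$ trivial on $k$. If $v(g)$ is even, then $\partial_v\beta=0$ by \eqref{4.1}. If $v(g)$ is odd, then some $v(f_j)$ is odd by Lemma~\ref{4.2}. Since $f_j=q(x_j)$ in $F'$, we have $e\cup(f_j)=0$ by (P2). Hence \eqref{4.1} gives
\[
\partial_v\beta=e_{\kappa(v)}=\partial_v(e\cup(f_j))=0.
\]

(2) Suppose that $\beta$ is the image of $\gamma\in\rmH^{n+1}(k)$. The field $F$ is obtained from $k(u,w)$ by passing successively to the function fields of the four quadrics $q(x_j)=f_j$. Applying (P3) four times, we see that the kernel of $\rmH^{n+1}(k(u,w))\to\rmH^{n+1}(F)$ is generated by the classes $e\cup(f_j)$. Hence there exist $\epsilon_1,\dots,\epsilon_4\in\{0,1\}$ such that $h=g\prod_jf_j^{\epsilon_j}$ satisfies
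\[
e\cup(h)=\gamma\qquad\text{in }\rmH^{n+1}(k(u,w)).
\]
Consider the sum of the orders of a function along the three lines $u=1$, $w=1$ and $u+w=1$. It is $1$ for $g$, and it is $0$ or $2$ for each $f_j$. Thus $h$ has odd order along one of these lines. Taking the residue along this line, we find that $e$ vanishes over its function field. This field is purely transcendental over $k$, so we have $e=0$. This contradicts (P1).
\end{proof}

\section{Proof of the main theorem}\label{sec:5}

In this section, we take $R=\Z$ and fix $n\ge3$.

The lattice $E_8$ is even and unimodular, so $x\mapsto(x,x)/2$ is a non-degenerate quadratic form over $\Z$. Let $q$ be the orthogonal sum of $2^{n-3}$ copies of this form. Since $E_8$ is a lattice in the standard Euclidean space $\Q^8$ and $\langle2,2\rangle\cong\langle1,1\rangle$ over $\Q$, the form $q_\Q$ is isometric to the sum of $2^n$ squares. It is therefore an $n$-fold Pfister form. We put $q'=q\perp q$ and define
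\[
X_0=X(q,q'),\qquad X_r=X(q)^r\quad(r\ge1).
\]
These schemes are smooth and projective over $\Z$. Their fibers are geometrically connected by Lemma~\ref{3.2}.

\begin{lemma}\label{5.1}
For every $r\ge0$, the variety $X_{r,\Q}$ is unirational over $\Q$.
\end{lemma}

\begin{proof}
Since $V(q,q')$ dominates $V(q)$, it suffices to treat $V(q,q')_\Q$. Let $S$ be the rational surface $a^2+b^2+c^2=1$ over $\Q$. The functions $u=a^2$ and $w=b^2$ define a dominant rational map from $S$ to $U_\Q$. In $\Q(S)$, we have
\begin{gather*}
f_1=a^2,\qquad f_2=b^2,\qquad f_3=(ab+c^2)^2+(ac-bc)^2,\\
f_4=(ac)^2+(c^2)^2,\qquad g=a^2+c^2.
\end{gather*}
Hence the fiber of $V(q,q')\to U$ over $\Spec\Q(S)$ is a product of five smooth quadrics, each with a rational point. Its function field is purely transcendental over $\Q(S)$, and hence over $\Q$. This field contains the function field of $V(q,q')_\Q$.
\end{proof}

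\begin{lemma}\label{5.2}
For every $r\ge0$, the manifold $X_r(\R)$ has exactly $2^r$ connected components. Each of them contains a point of $X_r(\Q)$.
\end{lemma}

\begin{proof}
The functions $f_1,\dots,f_4$ are all positive at a point of $U(\R)$ if and only if $u,w>0$ and the three numbers $1-u$, $1-w$, $1-u-w$ have the same sign. The set of such points is the union of the two convex sets
\[
T_+=\{u>0,\ w>0,\ u+w<1\},\qquad T_-=\{u>1,\ w>1\}.
\]
We have $g>0$ on $T_+$ and $g<0$ on $T_-$. Since $q$ and $q'$ are positive definite, we obtain homeomorphisms
\begin{align*}
V(q)(\R)&\cong(T_+\sqcup T_-)\times(S^{2^n-1})^4,\\
V(q,q')(\R)&\cong T_+\times(S^{2^n-1})^4\times S^{2^{n+1}-1},
\end{align*}
where $S^d$ is the sphere of dimension $d$.

In a smooth irreducible variety over $\R$, the real points of a non-empty Zariski open subset are dense in the real locus. Hence $X_0(\R)$ is connected, and $X_1(\R)$ is the union of the closures of two connected sets. The morphism $X_1\to B\to\bfP^2$ sends these closures into the closures of $T_+$ and $T_-$ in $\bfP^2(\R)$. The closure of $T_+$ lies in the affine plane and satisfies $u+w\le1$, while the affine points of the closure of $T_-$ satisfy $u+w\ge2$. Thus the closures are disjoint, and $X_1(\R)$ has two components. It follows that $X_r(\R)$ has $2^r$ components.

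Both $T_+$ and $T_-$ contain rational points, and $q_\Q$ and $q'_\Q$ represent every positive rational number. This gives the last assertion.
\end{proof}

\begin{thm}\label{main}
For every $r\ge0$, the scheme $X_r$ has the three properties stated in Theorem~\ref{0.1}.
\end{thm}

\begin{proof}
By Lemmas~\ref{5.1} and~\ref{5.2}, it remains to prove (2). If $k$ has characteristic $p>0$, then $-1$ is a sum of two squares in $k$, and $q_k$ is isotropic by the Chevalley--Warning theorem. Together with (P5), this shows that, for every field $k$, the form $q_k$ is isotropic if and only if $-1$ is a sum of $2^{n-1}$ squares in $k$. In that case $q'_k$ is also isotropic, and $X_{r,k}$ is rational by Lemma~\ref{3.2}.

We now assume that $q_k$ is anisotropic. Then $k$ has characteristic $0$.

First, let $r\ge1$. Let $F$ and $F'$ be the function fields of $X_{1,k}$ and $X_{r,k}$, and embed $F$ in $F'$ by the first projection. The field $F'$ is the function field of the smooth $F$-variety $X(q)^{r-1}_F$, which has a rational point by Lemma~\ref{5.2}. Specialization at this point shows that $\rmH^{n+1}(F)\to\rmH^{n+1}(F')$ is injective. By Proposition~\ref{4.3}, the image of $\beta$ is a non-constant element of $\rmH^{n+1}_{\nr}(F'/k)$. Hence $X_{r,k}$ is not stably rational.

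Next, let $r=0$. Let $k'$ be the function field of the projective quadric $q'=0$ over $k$. Since $q'$ has rank $2^{n+1}$, the form $q_{k'}$ is anisotropic by (P4). By the previous case, $X_{1,k'}$ is not stably rational over $k'$. On the other hand, $q'_{k'}$ is isotropic, so $X_{0,k'}$ is birational to the product of $X_{1,k'}$ and an affine space, as in the proof of Lemma~\ref{3.2}. Thus $X_{0,k'}$ is not stably rational over $k'$, and so $X_{0,k}$ is not stably rational over $k$.
\end{proof}

\begin{remark}
Let $A_0$ denote the Chow group of zero-cycles of degree $0$. Counting the real points of a zero-cycle on each component modulo $2$ defines a homomorphism $\CH_0(X_{r,\R})\to(\Z/2\Z)^{2^r}$; see \cite{CI81}. By Lemma~\ref{5.2}, the group $A_0(X_{r,\Q})$ therefore surjects onto $(\Z/2\Z)^{2^r-1}$. In contrast, we have $A_0(X_{r,\Q_p})=0$ for every prime $p$, since $X_{r,\Q_p}$ is rational.
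\end{remark}

\section{Hasse principle}\label{sec:6}

In this section, we apply the construction to a binary norm form.

\subsection{The Brauer--Manin obstruction}

Let $K$ be a number field, and let $R=\calO_K$. Let $L$ be a quadratic extension of $K$ that is unramified at every finite place and ramified at a real place $v_0$. Let $q\colon\calO_L\to\calO_K$ be the norm form. It is non-degenerate because $\calO_L$ is \'etale over $\calO_K$. The form $q_K$ is a $1$-fold Pfister form whose symbol is the character $\chi$ of $L/K$.

\begin{lemma}\label{6.1}
There exists a non-degenerate quadratic form $q'$ of rank $8$ over $\calO_K$ that is negative definite at $v_0$ and positive definite at the other real places.
\end{lemma}

\begin{proof}
The real quadratic spaces of signatures $(8,0)$, $(4,4)$ and $(0,8)$ have the same discriminant and the same Hasse invariant. Hence the product formula still holds if we change the hyperbolic space of dimension $8$ to a definite space at each real place. By the existence theorem for quadratic spaces with prescribed localizations \cite[72:1]{OM63}, there is a quadratic space over $K$ that is hyperbolic at every finite place and has the required signatures. Any lattice in it is integral and non-degenerate at almost all finite places. We replace it by a hyperbolic lattice at the remaining ones.
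\end{proof}

\begin{thm}\label{hasse}
The scheme $X=X(q,q')$ is smooth and projective over $\calO_K$ and has geometrically rational fibers. We have $X(K_v)\ne\emptyset$ for every place $v$ of $K$, and we have $X(K)=\emptyset$.
\end{thm}

\begin{proof}
The first assertion follows from Theorem~\ref{2.5} and Lemma~\ref{3.2}. We put $V=V(q,q')$.

A smooth projective geometrically rational variety over a finite field has a rational point by \cite{Es03}. Hence Hensel's lemma gives $X(K_v)\ne\emptyset$ for every finite place $v$. At a real place, $q$ represents all positive numbers. With the notation in the proof of Lemma~\ref{5.2}, the scheme $V$ thus has points above $T_-$ at $v_0$ and points above $T_+$ at the other real places. There is no condition at the complex places.

The character $\chi$ lies in $\rmH^1(\Spec\calO_K,\Z/2\Z)$, and $g$ is a unit on $V$. They define a cyclic algebra $\alpha=(\chi,g)\in\Br(V)$. The points of codimension $1$ of $X$ outside $V$ lie in the generic fiber, since the components of $X-V$ are smooth over $\calO_K$. By Proposition~\ref{4.3}(1) with $n=1$, the residues of $\alpha$ at these points vanish. On a regular integral noetherian scheme, a Brauer class extending to all points of codimension $1$ extends to the whole scheme by purity; see \cite{Ce19}. Hence we have $\alpha\in\Br(X)$.

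We compute the local invariants of $\alpha$. For a finite place $v$, every point of $X(K_v)$ extends to $\calO_{K_v}$, and $\Br(\calO_{K_v})=0$. Thus the invariant is $0$. For a real place $v$ and $P\in V(K_v)$, the invariant of $\alpha(P)$ is $1/2$ if and only if $L/K$ is ramified at $v$ and $g(P)<0$. Since $g=q'(z)$ on $V$, this happens if and only if $v=v_0$. The invariant is locally constant on $X(K_v)$, in which $V(K_v)$ is dense. So the same description holds for every $P\in X(K_v)$.

The sum of the invariants is therefore $1/2$ at every point of $\prod_vX(K_v)$. By the reciprocity law, it would be $0$ at a point of $X(K)$.
\end{proof}

\subsection{Example}

Let $d>0$ be a squarefree integer divisible by a prime $p\equiv3\bmod4$, and put $K=\Q(\sqrt d)$. By genus theory, $L=K(\sqrt{-p})$ is unramified over $K$ at every finite place. It is ramified at both real places, so Theorem~\ref{hasse} applies. The resulting scheme has relative dimension $2+4+7=13$. For $d=3$, we have $\calO_L=\Z[\zeta_{12}]$, and the first four equations are
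\[
s_j^2+\sqrt3\,s_jt_j+t_j^2=f_j\qquad(1\le j\le4).
\]

\end{document}
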